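\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Critical norm and scattering for NLS]{Critical norm bounds and scattering for defocusing energy-supercritical Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

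\begin{abstract}
We show that a solution of the defocusing energy-supercritical Schr\"odinger equation whose critical Sobolev norm stays below $A$ has Strichartz norm at most $\exp(A^C)$, and is therefore global and scatters. No symmetry is assumed, and every supercritical power is allowed in dimensions $3$ to $6$. If a solution with slightly more regular data blows up at time $T$, its critical norm grows at least like a power of $|\log(T-t)|$. It follows that the energy-supercritical theorems of Duyckaerts and Phan on perturbations of a defocusing power hold without their conjectural hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General setting}
We study the long time behaviour of the solutions of
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=g(u),\qquad x\in\R^d,
\end{equation}
where $g$ is a lower order perturbation of the defocusing power $F(u)=|u|^pu$, and of the model equation
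\begin{equation}\label{NLSh}
i\partial_tu+\Delta u=F(u).
\end{equation}
The scaling of \eqref{NLSh} preserves the $\dot H^s$ norm, where, throughout the paper,
\[
s=\frac d2-\frac2p .
\]
When $s>1$, no conservation law controls this norm, and smooth solutions can blow up \cite{MRRS,BCGS}. The \emph{critical norm conjecture} asserts that a solution of \eqref{NLSh} which is bounded in $\dot H^s$ is global and scatters.

Duyckaerts and Phan \cite{DP} reduced the corresponding question for \eqref{NLS} to this conjecture, which is their Property 1.1 with $A_0=\infty$. Assuming it, they prove global existence for $H^s$ solutions of \eqref{NLS} that are bounded in $\dot H^s$ \cite[Theorem 1.2]{DP}, and scattering if moreover $s>1$ and $g$ is defocusing \cite[Theorem 1.5]{DP}. We prove the conjecture, with an explicit bound, in the following range.

\begin{assumption}\label{A}
$d\geq3$, $s\geq1$, $p>1$, and either $p$ is an even integer or $\lceil s\rceil<p+1$.
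\end{assumption}

The last condition ensures that $F\in C^{\lceil s\rceil}$. \emph{If $3\leq d\leq6$, Assumption \ref{A} holds for every energy-supercritical power $p>\frac4{d-2}$.}

\subsection{Spacetime bounds and blow-up rate}
The Strichartz space $\dot S^s$ and the notion of solution are recalled in Section \ref{S:prelim}. We write $T_+$ for the maximal forward time of existence.

\begin{theorem}\label{T:main}
Under Assumption \ref{A}, there exists $C=C(d,p)$ with the following property. If $A\geq2$ and $u$ is a solution of \eqref{NLSh} on an interval $I$ with $\sup_{t\in I}\|u(t)\|_{\dot H^s}\leq A$, then
\[
\|u\|_{\dot S^s(I)}\leq\exp(A^C).
\]
In particular, if $u$ is bounded in $\dot H^s$ on $[0,T_+)$, then $T_+=\infty$ and $e^{-it\Delta}u(t)$ converges in $\dot H^s$ as $t\to\infty$.
\end{theorem}

To our knowledge, even the last assertion was open for nonradial solutions when $d\in\{3,4\}$ and $p>4$. For $d=3$ this is the entire supercritical range. The theorem also applies to the energy-critical equation in dimensions $3$, $4$ and $5$. There it bounds the Strichartz norm of every solution of energy $E$ by $\exp((2+E)^C)$.

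\begin{theorem}\label{T:rate}
Under Assumption \ref{A}, there exists $c=c(d,p)>0$ with the following property. Let $u$ be a solution of \eqref{NLSh} with $u(0)\in\dot H^s\cap\dot H^{s'}$ for some $s'>s$, and $T_+<\infty$. Then, for all $t$ close to $T_+$,
\[
\sup_{0\leq t'\leq t}\|u(t')\|_{\dot H^s}\geq|\log(T_+-t)|^{c}.
\]
\end{theorem}

A logarithmic rate is the one to expect. The asymptotically self-similar solutions of \cite{BCGS} have profiles that decay like $|x|^{-2/p}$, which formally gives the rate $|\log(T_+-t)|^{1/2}$. Our proof does not reach the exponent $1/2$.

\subsection{Global well-posedness and scattering for general nonlinearities}
Let $n=\lceil s\rceil$. We say that $g_*:\C\to\C$ has \emph{order} $p_*$ in either of two cases: $g_*$ is a homogeneous polynomial of degree $p_*+1$ in $z,\bar z$; or $p_*\geq n-1$, $g_*\in C^n$ and $|d^jg_*(z)|\leq C|z|^{p_*+1-j}$ for $0\leq j\leq n$. Under Assumption \ref{A}, $F$ has order $p$.

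\begin{assumption}\label{B}
Assumption \ref{A} holds, and $g=F+\sum_jg_j$, where the sum is finite and $g_j$ has order $p_j$, with $\max(1,\frac4d)<p_j<p$. Moreover $g(z)=G'(|z|^2)z$ for a real $C^1$ function $G$ with $G(0)=0$.
\end{assumption}

This covers all the nonlinearities of \cite{DP} whose leading term is defocusing and energy-critical or supercritical (Remark \ref{R:DP}).

\begin{theorem}\label{T:general}
Under Assumption \ref{B}, let $u$ be an $H^s$ solution of \eqref{NLS} which is bounded in $\dot H^s$ on $[0,T_+)$. Then $T_+=\infty$. If in addition $\rho\,G'(\rho)\geq G(\rho)$ for all $\rho\geq0$, then $e^{-it\Delta}u(t)$ converges in $H^s$ as $t\to\infty$.
\end{theorem}

Thus Property 1.1 can be deleted from \cite[Theorem 1.5]{DP} in all cases. Theorem \ref{T:main} also supplies this hypothesis for the small mass result \cite[Theorem 1.7]{DP}. We do not treat $s<1$, $p\leq1$, or a focusing leading term.

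The proofs use no profile decomposition. We attach to each time $t$ and frequency $N$ a scale-invariant number $\mu(t,N)$, the mean size of the high-frequency part of $F(u)$ on $[t-N^{-2},t]$. Suppose that $\mu$ is of size $\eps\ll1$ at this and larger scales, and that the linear evolution of the data is negligible there. By dispersion, the wave coming from the past has amplitude $\eps$. After subtracting this wave and the low frequencies from $u$, we are left with a function of mass $\eps^2$. The interaction Morawetz inequality for this remainder gives the \emph{superlinear} bound $\mu(t,N)\lesssim\eps^{1+\sigma}$.

Consequently, each concentration of $u$ is linked, by a chain of concentrations at lower and lower frequencies, to a concentration of the linear evolution. Every link is visible in the $\dot H^s$ norm of $u$ at one fixed time, so the chain has at most $A^C$ links.

\subsection{Previous works}
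Following the method of Kenig and Merle \cite{KM}, Killip and Visan \cite{KV10} proved the critical norm conjecture for some supercritical powers in dimensions $d\geq5$. Their range was enlarged by Li and Li \cite{LL}, and recently by Liu (see the references in \cite{BCGS}). In dimension $4$, the range $1<s\leq\frac32$ is treated in \cite{MMZ,DMMZ}, and radial solutions with $s>\frac32$ in \cite{LZ}. In dimension $3$, Murphy \cite{Mu} treated radial solutions. These proofs are by compactness and give no explicit bound. Bulut \cite{Bu} obtained quantitative bounds for radial solutions with $p=6$.

For $s=1$, the bound of Theorem \ref{T:main} is due to Tao \cite{Tao} in the radial case, whereas the nonradial proofs \cite{CKSTT,RV} give bounds of tower type. A logarithmic lower bound on the critical norm was proved by Merle and Rapha\"el \cite{MR} for radial solutions of the focusing equation with $0<s<1$.

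Several of our tools come from earlier work. The interaction Morawetz inequality and its frequency localization are due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT04,CKSTT}; see also \cite{KV12}. The control of low frequencies by Duhamel's formula and dispersion follows \cite{KV10}. Applying almost conservation laws to the solution minus a rough or low-amplitude linear wave is in the spirit of Bourgain's high-low method \cite{Bo98} and of the work on random data \cite{SSW}. Counting scales of concentration goes back to \cite{Bo99,Tao}.

The closest arguments are those of Su and Zhao \cite{SZ} and Chung and Han \cite{CH} on the focusing energy-critical equation in dimension $3$. For an almost periodic solution, they close a Morawetz estimate together with a bound on time averages of $\|F(u)\|_{L^1}$, absorbing the errors by means of compactness. The new points here are the superlinear estimate (Proposition \ref{P:super}) and the resulting comparison with the linear flow (Theorem \ref{T:compare}).

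\subsection{Outline}
Section \ref{S:prelim} contains the preliminaries. In Section \ref{S:compare} we deduce the comparison theorem from the superlinear estimate, which is proved in Section \ref{S:super}. Theorems \ref{T:main} and \ref{T:rate} are proved in Section \ref{S:GWP}, and Theorem \ref{T:general} in Section \ref{S:scatt}.

\section{Preliminaries and Cauchy theory}\label{S:prelim}

\subsection{Notations and function spaces}
Assumption \ref{A} is in force from now on. Unless otherwise stated, constants $C,c$ depend only on $d$, $p$ and $g$. We write $\|\cdot\|_k$ for the norm of $L^k(\R^d)$, and set
\[
q=\frac{dp}2,\qquad r=\frac{2d}{d+3},\qquad r'=\frac{2d}{d-3},\qquad a=r(p+1),\qquad b=\frac{2dp}3,
\]
with $r'=\infty$ if $d=3$. Then $\dot H^s\subset L^q$ and
\begin{equation}\label{exponents}
dp>6,\qquad 2<p+1\leq a<q<b,\qquad\frac1r=\frac12+\frac pb,\qquad\frac12=\frac1{r'}+\frac pb .
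\end{equation}
The first inequality follows from $p\geq\frac4{d-2}$ if $d\leq5$, and from $p>1$ if $d\geq6$.

Frequencies $N,N',K$ belong to $2^{\mathbb Z}$. Let $P_{\leq N}$ be the multiplier with symbol $\varphi(\xi/N)$, where $\varphi$ is smooth, real and radial, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Let $P_{>N}=1-P_{\leq N}$ and $P_N=P_{\leq N}-P_{\leq N/2}$. The dispersive and Bernstein inequalities give
\begin{equation}\label{disp}
\|e^{it\Delta}\phi\|_{r'}\leq C|t|^{-3/2}\|\phi\|_r,\qquad\|P_1e^{it\Delta}\phi\|_{r'}\leq C(1+|t|)^{-3/2}\|\phi\|_r .
\end{equation}

Let $S^0(I)=L^\infty(I,L^2)\cap L^2(I,L^{\frac{2d}{d-2}})$ and $N^0(I)=L^1(I,L^2)+L^2(I,L^{\frac{2d}{d+2}})$. The spaces $\dot S^\alpha$ and $S^\alpha$ are normed by $\||\nabla|^\alpha u\|_{S^0}$ and $\|\langle\nabla\rangle^\alpha u\|_{S^0}$. We use freely the Strichartz estimates, including the endpoint \cite{KT}, and the Sobolev embedding
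\begin{equation}\label{embed}
\|u\|_{L^m_tL^k_x}\leq C_{m,k}\|u\|_{\dot S^\alpha},\qquad m\geq2,\quad k<\infty,\quad\alpha=\frac d2-\frac2m-\frac dk\geq0.
\end{equation}
A \emph{solution} on $I$ is a function $u\in C(I,\dot H^s)$ which belongs to $\dot S^s(J)$ for all compact $J\subset I$ and satisfies Duhamel's formula. For an \emph{$H^s$ solution} we use $H^s$ and $S^s$ instead.

\subsection{Preliminary nonlinear estimates}
We recall the fractional chain rule (\cite[Appendix]{Ka}, \cite[Lemma 3.3]{AK}; for polynomials it is the product rule). If $g_*$ has order $p_*$ and $k,k_1,k_2\in(1,\infty)$, then
\begin{equation}\label{chain}
\big\||\nabla|^sg_*(\phi)\big\|_k\leq C\|\phi\|_{k_1}^{p_*}\big\||\nabla|^s\phi\big\|_{k_2},\qquad\frac1k=\frac{p_*}{k_1}+\frac1{k_2}.
\end{equation}

\begin{lemma}\label{L:NL}
Let $\phi\in\dot H^s$ and $z=P_{\leq1}\phi$. Then
\begin{gather}
\|P_{>1}F(z)\|_r+\|P_{>1}F(z)\|_2\leq C\|z\|_b^p\|\phi\|_{\dot H^s},\label{NL1}\\
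\|P_{>1}F(\phi)\|_r\leq C\|P_{>1}\phi\|_a^{p+1}+C\|z\|_b^p\|\phi\|_{\dot H^s}\leq C\|\phi\|_{\dot H^s}^{p+1}.\label{NL2}
\end{gather}
\end{lemma}

\begin{proof}
The $L^2$ bound follows from \eqref{chain} with $(k_1,k_2)=(dp,\frac{2d}{d-2})$ and Bernstein's inequality. If $d\geq4$, the $L^r$ bound is \eqref{chain} with $(k_1,k_2)=(b,2)$. If $d=3$, then $r=1$, $b=2p$ and $s<2$. Using the Gagliardo--Nirenberg inequality $\|\nabla z\|^2_{4p/(p+1)}\leq C\|z\|_{2p}\|\nabla^2z\|_2$, we get
\[
\|P_{>1}F(z)\|_1\leq C\|\Delta F(z)\|_1\leq C\|z\|_{2p}^p\|\nabla^2z\|_2\leq C\|z\|_b^p\|\phi\|_{\dot H^s}.
\]
Finally, \eqref{NL2} follows from \eqref{NL1}, \eqref{exponents} and the pointwise bound $|F(\phi)-F(z)|\leq C|P_{>1}\phi|^{p+1}+C|z|^p|P_{>1}\phi|$.
\end{proof}

\begin{remark}\label{R:DP}
In \cite{DP}, $g-F$ belongs to $C^{n+1}$, and its $j$-th derivatives are bounded by $C(|z|^{p_1+1-j}+|z|^{p_2+1-j})$, where $\max(1,\frac4d)<p_1\leq p_2<p$. Moreover, either $g$ is a polynomial or $n\leq p$. In the first case, and if $s\geq1$, Assumption \ref{B} is clear. In the second, subtract from $g-F$ its Taylor polynomial of degree $n-1$ at $0$, whose monomials have order at least $p_1$. Then split the remainder with a smooth cutoff near $0$. The two pieces have orders $\max(p_1,n-1)$ and $\max(p_2,n-1)$, so Assumption \ref{B} holds again.
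\end{remark}

\subsection{Cauchy theory}
Let $\max(2,p)<m<\infty$, $\frac2m+\frac dk=\frac2p$ and $Z=L^m_tL^k_x$, so that $\dot S^s\subset Z$. Apply the Strichartz estimates for the admissible pair with reciprocals $(\frac12-\frac p{2m},\frac12-\frac p{2k})$, together with \eqref{chain} or H\"older's inequality. For $t_0\in J$ and $\alpha\in\{0,s\}$ we obtain
\begin{equation}\label{Strich}
\Big\|\int_{t_0}^te^{i(t-t')\Delta}F(u(t'))\,dt'\Big\|_{\dot S^\alpha(J)}\leq C_m\|u\|_{Z(J)}^p\|u\|_{\dot S^\alpha(J)}.
\end{equation}
Similarly, under Assumption \ref{B},
\begin{equation}\label{lower}
\|g_j(u)\|_{L^1_tH^s_x}\leq C\|u\|_{L^{2p_j}_tL^{dp_j}_x}^{p_j}\|u\|_{S^s}.
\end{equation}
These estimates give local existence for \eqref{NLS} in $H^s$, by a contraction for the $S^0$ distance \cite{CW,Ka}. They also give local existence for \eqref{NLSh} in $\dot H^s$, by passing to the limit from the data $P_{>N}u_0$ as $N\to0$. Hence, if a maximal solution belongs to $\dot S^s([0,T_+))$, then $T_+=\infty$ and $e^{-it\Delta}u(t)$ converges in $\dot H^s$. The same holds for $H^s$ solutions of \eqref{NLS}, with $S^s$ and $H^s$. These solutions conserve the mass.

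\subsection{Interaction Morawetz inequality}
Let
\[
\BB(w)=\sup_NN^{3-d}\|P_Nw\|_4^4 .
\]
By Bernstein's inequality, $\BB(w)\leq C\|w\|_{H^1}^4$. The next lemma is the inequality of \cite{CKSTT04,CKSTT} with a source term.

\begin{lemma}\label{L:Mor}
Let $J$ be a compact interval, and let $w\in C(J,H^1)\cap S^1(J)$ solve $i\partial_tw+\Delta w=\NN\in N^0(J)$. Put $Y=\frac x{|x|}*|w|^2$ and $\Pi=\sup_J\|w\|_2\|\nabla w\|_2$. Then $|Y|\leq\|w\|_2^2$, $0\leq\Div Y\leq C\Pi$, and
\[
c\int_J\BB(w)+\int_J\!\int\Re\big(2\NN\,Y\cdot\nabla\bar w+\NN\bar w\Div Y\big)\leq2\Pi\sup_J\|w\|_2^2+2\Pi\int_J\!\int|\Im(\NN\bar w)|.
\]
\end{lemma}

\begin{proof}
Let $\rho=|w|^2$, $j=\Im(\bar w\nabla w)$ and $\psi=|x|$. Since $\Div Y=(d-1)|x|^{-1}*\rho$, the bound on $\Div Y$ is Hardy's inequality. We may assume that $w$ is smooth in $x$: apply the result to $P_{\leq N}w$ and let $N\to\infty$, noting that $Y$ and $\Div Y$ converge uniformly. We have
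\begin{gather*}
\partial_t\rho+2\Div j=2\Im(\NN\bar w),\\
\partial_tj+2\Div\Re(\nabla w\otimes\nabla\bar w)-\tfrac12\nabla\Delta\rho=\Re(\NN\nabla\bar w-w\nabla\bar\NN).
\end{gather*}
Therefore, summing over $k$ and $l$,
\begin{align*}
\frac d{dt}\int Y\cdot j={}&2\iint\partial_{kl}\psi(x-x')\big[\Re(\partial_kw\,\partial_l\bar w)(x)\rho(x')-j_k(x)j_l(x')\big]\\
&-\frac12\int(\Delta^2\psi*\rho)\rho+\int\Re\big(2\NN\,Y\cdot\nabla\bar w+\NN\bar w\Div Y\big)\\
&+2\int j\cdot\big(\nabla\psi*\Im(\NN\bar w)\big).
\end{align*}
The first term is nonnegative, by the convexity of $\psi$ and the Cauchy--Schwarz inequality. The second equals $4\pi\|w\|_4^4$ if $d=3$, and $c\iint|x-x'|^{-3}\rho(x)\rho(x')$ if $d\geq4$. In both cases it is at least $c\BB(w)$. Indeed, if $\chi_N$ is the modulus of the kernel of $P_N$, then $|P_Nw|^2\leq C\chi_N*\rho$ and $\chi_N*\chi_N\leq CN^{d-3}|x|^{-3}$. We conclude by integrating in time and using $\|j\|_1\leq\Pi$.
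\end{proof}

\section{Comparison with the linear flow}\label{S:compare}

\subsection{Statement}
In Sections \ref{S:compare}--\ref{S:GWP}, $u$ is a solution on a compact interval $I=[T_0,T_1]$ of
\begin{equation}\label{forced}
i\partial_tu+\Delta u=F(u)+h,\qquad\sup_I\|u\|_{\dot H^s}+\|h\|_{L^1(I,\dot H^s)}\leq A,\qquad A\geq2.
\end{equation}
The source $h$ will contain the lower order terms of $g$. \emph{We write $X\lesssim X'$ when $X\leq A^CX'$.}

We set $h=0$ outside $I$, and continue $u$ by the free flow for $t>T_1$. Let $u_L$ be the solution of $i\partial_tu_L+\Delta u_L=h$ with $u_L(T_0)=u(T_0)$. Then
\begin{equation}\label{Duhamel}
u(t)=u_L(t)-i\int_{T_0}^{\min(t,T_1)}e^{i(t-t')\Delta}F(u(t'))\,dt',\qquad t\geq T_0.
\end{equation}

For two points $Q=(t,N)$ and $Q'=(t',N')$ of $\R\times2^{\mathbb Z}$, let
\[
D(Q,Q')=\max(N,N')^2\big(\min(N,N')^{-2}+|t-t'|\big)\geq1 .
\]
This is the larger of $N^2(N'^{-2}+|t-t'|)$ and the symmetric expression. Since
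\[
N^2(N''^{-2}+|t-t''|)\leq N^2|t-t'|+N^2N'^{-2}D(Q',Q''),
\]
we have $D(Q,Q'')\leq D(Q,Q')D(Q',Q'')$. We measure the linear evolution by
\begin{gather*}
\lambda(Q)=N^{-2/p}\Big(\|P_Ne^{i(t-T_0)\Delta}u(T_0)\|_\infty+\int_I\|P_Ne^{i(t-t')\Delta}h(t')\|_\infty\,dt'\Big),\\
\Lambda(Q)=\sup_{Q'}\frac{\lambda(Q')}{D(Q,Q')}.
\end{gather*}
Then $\|P_Nu_L(t)\|_\infty\leq N^{2/p}\lambda(Q)$ and $\Lambda(Q')\leq D(Q,Q')\Lambda(Q)$. For $t^*\in I$, put
\[
c_N(t^*)=\|P_Nu(t^*)\|_{\dot H^s}+\|P_Nh\|_{L^1(I,\dot H^s)} .
\]
By Minkowski's and Bernstein's inequalities,
\begin{equation}\label{Lambdabound}
\sum_Nc_N(t^*)^2\lesssim1,\qquad\Lambda(t,N)\leq C\sup_{N'}\min\Big(\frac N{N'},\frac{N'}N\Big)^2c_{N'}(T_0)\lesssim1 .
\end{equation}
We fix $\delta=\frac1{2dp}$.

\begin{theorem}\label{T:compare}
For all $t\geq T_0$ and all $N$,
\[
N^{-2/p}\|P_Nu(t)\|_\infty\leq\exp(A^C)\,\Lambda(t,N)^{\delta/2}.
\]
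\end{theorem}

\subsection{Size of the nonlinearity}
Define
\[
f_N(t)=\|P_{>N}F(u(t))\|_r+\|P_{>N}u(t)\|_a^{p+1}\quad\text{for }t\in I,
\]
and $f_N=0$ outside $I$. Let
\[
\mu(Q)=N^{s+3/2}\int_{t-N^{-2}}^tf_N,\qquad M(Q)=\sup_{Q':\,N'\leq N}\frac{\mu(Q')}{D(Q,Q')^\delta}.
\]
The bound in \eqref{forced} and the quantities $D,\lambda,\Lambda,\mu,M$ are invariant under time translation and dyadic scaling. By \eqref{NL2} and scaling, $f_N\lesssim N^{1/2-s}$, so that $\mu\leq M\lesssim1$. If $N'\leq N$, then
\begin{equation}\label{mono}
f_N\leq Cf_{N'},\qquad M(Q')\leq D(Q,Q')^\delta M(Q).
\end{equation}
The first inequality holds because $P_{>N}=P_{>N}P_{>N'}$ when $N'\leq N/2$.

\begin{lemma}\label{L:Duh}
For $t\geq T_0$, $\|P_N(u-u_L)(t)\|_{r'}\leq CN^{3/2-s}M(t,N)$.
\end{lemma}

\begin{proof}
We may take $(t,N)=(0,1)$. By \eqref{Duhamel}, \eqref{disp} and $P_1=P_1P_{>1/4}$, the left-hand side is at most
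\[
C\sum_{j\geq0}(1+j)^{-3/2}\mu(-16j,\tfrac14)\leq CM(0,1)\sum_{j\geq0}(1+j)^{\delta-3/2}.\qedhere
\]
\end{proof}

The following estimate is the core of the paper. It is proved in Section \ref{S:super}.

\begin{proposition}\label{P:super}
There exists $\sigma=\sigma(d,p)>0$ such that, for all $Q$,
\[
\mu(Q)\lesssim\big(M(Q)+\Lambda(Q)^{\delta/2}\big)^{1+\sigma}.
\]
\end{proposition}

Before proving Theorem \ref{T:compare}, we draw two consequences.

\begin{lemma}\label{L:dicho}
There exists $\eta=A^{-C_1}$, with $C_1=C_1(d,p)$, such that for every $Q=(t,N)$ with $\mu(Q)>0$ one of the following holds:
\begin{itemize}
\item[(a)] $\mu(Q)\lesssim\Lambda(Q)^{\delta/2}$;
\item[(b)] there is $Q'=(t',N')$ with $N'\leq N$, $\mu(Q')\geq\eta$ and $D(Q,Q')\lesssim\mu(Q)^{-1/\delta}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $Q'$ with $N'\leq N$ and $2\mu(Q')\geq D^\delta M(Q)$, where $D=D(Q,Q')$. Then $D^\delta\mu(Q)\leq2\mu(Q')\lesssim1$, so (b) holds if $\mu(Q')\geq\eta$.

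Assume $\mu(Q')<\eta$. By \eqref{mono}, $M(Q')\leq2\mu(Q')$. Proposition \ref{P:super} gives
\[
\mu(Q')\lesssim\eta^\sigma\mu(Q')+\Lambda(Q')^{\delta/2}.
\]
If $C_1$ is large, the first term can be absorbed. Then $D^\delta\mu(Q)\lesssim\Lambda(Q')^{\delta/2}\leq D^{\delta/2}\Lambda(Q)^{\delta/2}$, which implies (a).
\end{proof}

\begin{lemma}\label{L:trace}
Let $t^*\in I$. If $\mu(t,N)\geq\eta$ and $|t-t^*|\lesssim N^{-2}$, then
\[
\sum_{N'}\min\Big(\frac N{N'},\frac{N'}N\Big)^4c_{N'}(t^*)^2\gtrsim1 .
\]
\end{lemma}

\begin{proof}
We may take $N=1$. There is an interval $J\subset I$, having $t^*$ as an endpoint, with $|J|\lesssim1$ and $\int_Jf_1\geq\eta/2$. Replacing $u(t)$ by $\bar u(-t)$ if necessary, we assume $J=[t^*,t^{**}]$. The restriction of $u$ to $J$ satisfies \eqref{forced} with the same $A$. Denote by $\mu^J$ and $\Lambda^J$ the corresponding quantities.

We have $\mu^J(t',N')\lesssim N'^2|J|$. Hence there is $N_0$, with $1\lesssim N_0\leq1$ and $N_0^{-2}\geq|J|$, such that $\mu^J(t',N')<\eta$ for all $t'$ and all $N'\leq N_0$. At the point $Q_0=(t^{**},N_0)$, alternative (b) of Lemma \ref{L:dicho} is thus excluded, while $\mu^J(Q_0)\gtrsim1$ by \eqref{mono}. So $\Lambda^J(Q_0)\gtrsim1$. The conclusion follows from \eqref{Lambdabound} applied on $J$.
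\end{proof}

\begin{proof}[Proof of Theorem \ref{T:compare}]
\emph{Step 1. If $\mu(Q_0)\geq\eta$, then $\Lambda(Q_0)\geq\exp(-A^C)$.}

We construct points $Q_j=(t_j,N_j)$ with $\mu(Q_j)\geq\eta$. Given $Q_j$, we have $\mu(t_j,N_j/2)\gtrsim1$ by \eqref{mono}, and we apply Lemma \ref{L:dicho} at $(t_j,N_j/2)$. In case (a), $\Lambda(Q_j)\gtrsim1$ and we stop. In case (b), we obtain $Q_{j+1}$ with
\[
N_{j+1}\leq N_j/2,\qquad D(Q_j,Q_{j+1})\lesssim1 .
\]
In particular $|t_{j+1}-t_j|\lesssim N_j^{-2}$.

Fix $t^*\in I\cap[t_0-N_0^{-2},t_0]$. Summing a geometric series, we get $|t_j-t^*|\lesssim N_j^{-2}$, uniformly in $j$. Apply Lemma \ref{L:trace} to each $Q_j$ and sum over $j$. As the $N_j$ are distinct dyadic numbers, the number of points is $\lesssim\sum_Nc_N(t^*)^2\lesssim1$. So the construction stops at some $j\leq A^C$, and
\[
\Lambda(Q_0)\geq\frac{\Lambda(Q_j)}{D(Q_0,Q_j)}\geq A^{-C(j+1)}\geq\exp(-A^{C'}).
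\]

\emph{Step 2. Conclusion.} Let $Q$ be any point with $\mu(Q)>0$. In case (b) of Lemma \ref{L:dicho}, Step 1 gives
\[
\Lambda(Q)\geq\Lambda(Q')/D(Q,Q')\geq\exp(-A^C)\mu(Q)^{1/\delta}.
\]
Since $\Lambda\lesssim1$, we have $\mu(Q)\leq\exp(A^C)\Lambda(Q)^{\delta/2}$ in both cases. Using $\Lambda(Q')\leq D(Q,Q')\Lambda(Q)$, we obtain the same bound for $M(Q)$. Finally, Lemma \ref{L:Duh} and Bernstein's inequality give $N^{-2/p}\|P_Nu(t)\|_\infty\leq\lambda(Q)+CM(Q)$.
\end{proof}

\section{Proof of the superlinear estimate}\label{S:super}

In this section we prove Proposition \ref{P:super}. We take $Q=(0,1)$ and set
\[
\eps=M(Q)+\Lambda(Q)^{\delta/2},\qquad f=f_1 .
\]
We must show that $\int_{-1}^0f\lesssim\eps^{1+\sigma}$. Since $\mu\leq M\lesssim1$, we may assume that $0<\eps\leq A^{-C_0}$ with $C_0$ large. We may also assume that $I\cap[-1,0]$ has positive length. Let $K\geq2$ be the dyadic number with
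\[
\eps^{-1/s}\leq K<2\eps^{-1/s}.
\]
We will write $u=z+y+w$, where $z$ contains the low frequencies and $y$ is the incoming wave at frequencies between $1$ and $K$.

\medskip
\emph{Step 1. Low frequencies.} Let $t\in I\cap[-2,0]$. Then $D(Q,(t,N))\leq3\max(N,N^{-1})^2$. Interpolating between $L^2$ and $L^\infty$, and using $\delta\leq3/d$ and $\lambda\lesssim1$, we get
\begin{equation}\label{uL}
\|P_Nu_L(t)\|_{r'}\lesssim N^{3/2-s}\lambda(t,N)^{\delta}\lesssim\eps^2N^{3/2-s}\max(N,N^{-1})^{2\delta}.
\end{equation}
With Lemma \ref{L:Duh} and \eqref{mono}, this yields
\[
\|P_Nu(t)\|_{r'}\lesssim\eps N^{3/2-s-2\delta},\qquad N\leq1.
\]
By Bernstein's inequality, $\|P_Nu\|_\infty\lesssim\eps N^{2/p-2\delta}$. Next,
\[
\|P_Nu\|_b\lesssim\eps^\vartheta N^{\frac1{2p}-2\delta},\qquad\vartheta=\min\Big(1,\frac d3-\frac1p\Big).
\]
This follows from Bernstein's inequality if $b\geq r'$, and from interpolation with $\|P_Nu\|_2\lesssim N^{-s}$ if $b<r'$. Now $2\delta<\frac1{2p}$, and $p\vartheta=\min(p,\frac{dp}3-1)>1$ by \eqref{exponents}. Summing over $N\leq1$, we see that $z=P_{\leq1}u$ satisfies
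\begin{equation}\label{z}
\|z(t)\|_\infty+\|\nabla z(t)\|_\infty\lesssim\eps,\qquad\|z(t)\|_b^p\lesssim\eps^{1+\sigma_1},
\end{equation}
for some $\sigma_1=\sigma_1(d,p)\in(0,1)$.

\medskip
\emph{Step 2. The incoming wave.} By the definition of $M$, $\int_{j-1}^jf\leq\eps(1+|j|)^\delta$ for $j\in\mathbb Z$. The weak $L^1$ bound for the maximal function of $f\mathbf 1_{[-4,1]}$ provides $\tau\in[-2,-1]$ such that $\int_{\tau-\ell}^{\tau+\ell}f\leq C\eps\ell$ for all $0<\ell\leq2$. Put $\omega(t)=(t-\tau)^{-1/2}$, so that $\omega\geq2^{-1/2}$ on $(\tau,0]$. A dyadic decomposition in time gives
\begin{equation}\label{max}
\int_{-\infty}^\tau\frac{f(t')}{(t-t')^{3/2}}\,dt'\leq C\eps\,\omega(t)\quad(\tau<t\leq0),\qquad\int_\tau^0\omega f\leq C\eps .
\end{equation}

From now on we work on $J=I\cap[\tau,0]$, whose left endpoint is $\tau'=\max(\tau,T_0)$. Let $P=P_{\leq K}-P_{\leq1}=P_{\leq K}P_{>1}$ and
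\[
y(t)=Pu_L(t)-iP\int_{T_0}^{\tau'}e^{i(t-t')\Delta}F(u(t'))\,dt' .
\]
The integral vanishes unless $\tau'=\tau$. We have $i\partial_ty+\Delta y=Ph$ and $y(\tau')=Pu(\tau')$, hence $\|y\|_{S^s(J)}\lesssim1$. Since $s\geq1$, \eqref{uL} gives $\|Pu_L\|_{r'}\lesssim\eps^2K\lesssim\eps$. Therefore, by \eqref{disp} and \eqref{max},
\begin{equation}\label{y}
\|y(t)\|_{r'}\lesssim\eps\,\omega(t).
\end{equation}

If $a\leq r'$, interpolation with $L^2$ gives $\|y\|_a^{p+1}\lesssim\|y\|_{r'}^{dp/3-1}$. If $a>r'$, then $s>\frac32$, and interpolation with $L^q$ gives $\|y\|_a^{p+1}\lesssim\|y\|_{r'}^{(2s-1)/(2s-3)}$. Both exponents exceed $1$, and $\|y\|_a\lesssim1$. Decreasing $\sigma_1$, we obtain
\begin{equation}\label{ya}
\|y(t)\|_a^{p+1}\lesssim\min(1,\eps\omega(t))^{1+\sigma_1}.
\end{equation}
Let $H=f+\min(1,\eps\omega)^{1+\sigma_1}$. By \eqref{max} and the change of variable $t=\tau+\eps^2t'$,
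\begin{equation}\label{H}
\int_JH\leq\sqrt2\int_J\omega H\leq C\eps .
\end{equation}

\medskip
\emph{Step 3. Equation for the remainder.} Let $v=z+y$ and $w=u-v=P_{>1}u-y$. Then $w\in C(J,H^s)\cap S^s(J)$, $w(\tau')=P_{>K}u(\tau')$, and
\begin{equation}\label{w0}
\|w(\tau')\|_2\lesssim\eps,\qquad\|w\|_{H^s}\lesssim1,\qquad\|w\|_a^{p+1}+\|y\|_a^{p+1}\lesssim H .
\end{equation}
Moreover $i\partial_tw+\Delta w=\Gamma+\EE$, where
\[
\Gamma=F(v+w)-F(v),\qquad\EE=P_{>1}F(v)-P_{\leq1}\Gamma+P_{>K}h .
\]
We have $|\Gamma|\leq C(|u|^p+|v|^p)|w|$ and $u,v\in L^\infty_tL^q_x$, so $\Gamma\in N^0(J)$. We claim that
\begin{equation}\label{E}
\int_J\|\EE\|_2\,dt\lesssim\eps .
\end{equation}
First, $\|P_{>K}h\|_{L^1_tL^2_x}\lesssim K^{-s}\leq\eps$. Next, by Bernstein's inequality, \eqref{exponents}, \eqref{z} and \eqref{w0},
\[
\|P_{\leq1}\Gamma\|_2\leq C\|\Gamma\|_r\lesssim\|w\|_a^{p+1}+\|y\|_a^{p+1}+\|z\|_b^p\|w\|_2\lesssim H+\eps .
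\]
Finally, by \eqref{NL1}, \eqref{exponents}, \eqref{z} and \eqref{y},
\[
\|P_{>1}F(v)\|_2\leq C\|F(z+y)-F(z)\|_2+\|P_{>1}F(z)\|_2\lesssim\eps\,\omega\,(1+\|y\|_b^p).
\]
Here $\omega\in L^{4/3}(J)$, and $\|y\|_{L^{4p}_tL^b_x}\lesssim1$ by \eqref{embed}. With \eqref{H}, this proves \eqref{E}.

\medskip
\emph{Step 4. Mass of the remainder.} Let
\[
V=|v|+K^{-1}|\nabla v|,\qquad R(t)=\int\big(V|w|^{p+1}+V^p|w|^2\big)\,dx .
\]
By \eqref{z}, $V\lesssim\eps+\tilde y$, where $\tilde y=|y|+K^{-1}|\nabla y|$. By Bernstein's inequality, $\tilde y$ also satisfies \eqref{y} and \eqref{ya}. We use the pointwise bounds
\[
|w|^{p+1}\leq|w|^2+|w|^a,\qquad\tilde y^p|w|^2\leq\tilde y\,(|w|^{p+1}+\tilde y^{p+1}),
\]
and $\|w\|_a^a\lesssim\|w\|_a^{p+1}$. By H\"older's inequality and \eqref{w0}, they give
\begin{equation}\label{R}
R\lesssim\eps\|w\|_2^2+\eps\,\omega H .
\end{equation}
We also have
\begin{equation}\label{pointwise}
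|\Gamma-F(w)|\leq C\big(|v||w|^p+|v|^p|w|\big),
\end{equation}
and $F(w)\bar w$ is real. Hence $\int|\Im(\Gamma\bar w)|\,dx\leq CR$.

Let $W=\sup_J\|w\|_2$. Integrating $\frac d{dt}\|w\|_2^2=2\int\Im((\Gamma+\EE)\bar w)$ and using \eqref{H}--\eqref{R}, we find $W^2\lesssim\eps^2+\eps W^2+\eps W$. If $C_0$ is large, this implies $W\lesssim\eps$. Going back to \eqref{R}, and interpolating with the $\dot H^s$ bound, we conclude that
\begin{equation}\label{mass}
\sup_J\|w\|_2\lesssim\eps,\qquad\sup_J\|\nabla w\|_2\lesssim\eps K,\qquad\int_JR\lesssim\eps^2 .
\end{equation}

\medskip
\emph{Step 5. Morawetz estimate.} We prove
\begin{equation}\label{bulk}
\int_J\BB(w)\,dt\lesssim\eps^4K .
\end{equation}
Apply Lemma \ref{L:Mor} with $\NN=\Gamma+\EE$. By \eqref{mass}, $|Y|\lesssim\eps^2$ and $\Div Y+\Pi\lesssim\eps^2K$. By \eqref{E} and \eqref{mass}, the right-hand side in the lemma is $\lesssim\eps^4K$, and so is the absolute value of the contribution of $\EE$ to the left-hand side.

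For the contribution of $\Gamma$, we introduce the relative potential energy
\[
\HH=\frac{|v+w|^{p+2}-|v|^{p+2}}{p+2}-\Re(F(v)\bar w)=\int_0^1\Re\big[(F(v+\vartheta w)-F(v))\bar w\big]\,d\vartheta .
\]
The real differential $dF(v)$ is a Hessian, hence symmetric. Thus
\[
\nabla\HH=\Re(\Gamma\nabla\bar w)+\Re\big[(\Gamma-dF(v)w)\nabla\bar v\big].
\]
An integration by parts gives, for almost every $t$,
\begin{multline*}
\int\Re\big(2\Gamma\,Y\cdot\nabla\bar w+\Gamma\bar w\Div Y\big)\\
=\int\big(\Re(\Gamma\bar w)-2\HH\big)\Div Y-2\int\Re\big[(\Gamma-dF(v)w)\,Y\cdot\nabla\bar v\big].
\end{multline*}
By \eqref{pointwise}, applied also with $\vartheta w$ in place of $w$,
\[
\Re(\Gamma\bar w)-2\HH\geq\frac p{p+2}|w|^{p+2}-C\big(V|w|^{p+1}+V^p|w|^2\big).
\]
This is the only place in this section where the defocusing sign matters. Since $p>1$, Taylor's formula gives
\[
|\Gamma-dF(v)w|\,|\nabla v|\leq C\big(|w|^{p+1}+|v|^{p-1}|w|^2\big)|\nabla v|\leq CK\big(V|w|^{p+1}+V^p|w|^2\big).
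\]
As $\Div Y\geq0$, the contribution of $\Gamma$ at time $t$ is at least $-A^C\eps^2KR(t)$. With \eqref{mass}, this proves \eqref{bulk}.

\medskip
\emph{Step 6. End of the proof.} By \eqref{exponents}, $p-\frac3d>\frac p2>\frac12$. So we can fix $\theta$ with
\[
\frac14<\theta<\frac12,\qquad2\theta\leq p-\frac3d,\qquad s(4\theta-1)<\frac14 .
\]
Define $k$ by $\frac{p+1-4\theta}k=\frac1r-\theta$. The first two conditions give $2\leq k<\infty$. By H\"older's and Bernstein's inequalities,
\begin{align*}
\|P_Nw\|_a^{p+1}&\leq\|P_Nw\|_4^{4\theta}\|P_Nw\|_k^{p+1-4\theta}\leq C\BB(w)^\theta N^{sp+\frac12-3\theta}\|P_Nw\|_2^{p+1-4\theta}\\
&\lesssim\BB(w)^\theta N^{sp+\frac12-3\theta}\min(\eps,N^{-s})^{p+1-4\theta}.
\end{align*}
For $N\leq K$, the exponent of $N$ is $sp+\frac12-3\theta>0$. For $N\geq K$, it is $\frac12-3\theta+s(4\theta-1)<0$. The sum of the $\|P_Nw\|_a$ is therefore controlled by the bound at $N=K$:
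\[
\|w\|_a^{p+1}\lesssim\BB(w)^\theta K^{\frac12-3\theta}\eps^{1-4\theta}.
\]
By \eqref{bulk} and H\"older's inequality in time,
\[
\int_J\|w\|_a^{p+1}\,dt\lesssim\eps K^{\frac12-2\theta}\leq\eps^{1+\frac{4\theta-1}{2s}} .
\]
By \eqref{NL2}, $f\lesssim\|w\|_a^{p+1}+\|y\|_a^{p+1}+\|z\|_b^p$. Using \eqref{z}, \eqref{ya} and $\sigma_1<1$, we obtain $\int_Jf\lesssim\eps^{1+\sigma}$ with $\sigma=\min(\sigma_1,\frac{4\theta-1}{2s})$. Since $J$ contains $I\cap[-1,0]$, Proposition \ref{P:super} is proved. \qed

\section{Global well-posedness and blow-up rate}\label{S:GWP}

Let $k>q$ be close to $q$, and define $m$ by $\frac2m=\frac2p-\frac dk$. Then $m\to\infty$ as $k\to q$. Let $\gamma=\frac\delta2(1-\frac2k)$. Interpolating the bound of Theorem \ref{T:compare} with $\|P_Nu\|_2\lesssim N^{-s}$, we get
\begin{equation}\label{Lk}
\|u(t)\|_k\leq\exp(A^C)\sum_NN^{2/m}\Lambda(t,N)^\gamma,\qquad t\geq T_0,
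\end{equation}
where $C$ does not depend on $k$.

Theorem \ref{T:main} follows from the next proposition with $h=0$, by exhausting the interval with compact subintervals.

\begin{proposition}\label{P:bound}
If $u$ satisfies \eqref{forced}, then $\|u\|_{\dot S^s(I)}\leq\exp(A^C)$. If moreover $u$ is an $H^s$ solution and $\sup_I\|u\|_2+\|h\|_{L^1(I,L^2)}\leq A$, then $\|u\|_{S^s(I)}\leq\exp(A^C)$.
\end{proposition}

\begin{proof}
Let $\nu$ be the measure $\sum_NN^2dt$ on $\R\times2^{\mathbb Z}$. By the endpoint Strichartz estimate and Bernstein's inequality, $N\|\lambda(\cdot,N)\|_{L^2(\R)}\leq Cc_N(T_0)$. Hence $\int\lambda^2d\nu\lesssim1$.

For $|t-t'|\leq N^{-2}$, the operator $e^{i(t-t')\Delta}P_{\leq4N}$ is uniformly bounded on $L^\infty$, so $\lambda(t,N)\leq C\lambda(t',N)$. Consequently,
\[
\Lambda(Q)^2\leq C\int\lambda(Q')^2D(Q,Q')^{-2}\,d\nu(Q').
\]
Since $\int_\R D(Q,Q')^{-2}N^2\,dt\leq2\min(N/N',N'/N)^2$, we obtain $\int\Lambda^2d\nu\lesssim1$. In other words, $L(t)=\sum_NN^2\Lambda(t,N)^2$ satisfies $\int_\R L\lesssim1$.

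Fix $k$ so close to $q$ that $m>\max(2,p)$ and $2/m<\gamma$. As $\Lambda(t,N)\lesssim\min(1,L(t)^{1/2}/N)$, the inequality \eqref{Lk} gives $\|u(t)\|_k\leq\exp(A^C)L(t)^{1/m}$. Thus $\|u\|_{Z(I)}\leq\exp(A^C)$, where $Z=L^m_tL^k_x$.

Divide $I$ into at most $\exp(A^C)$ intervals $J$ on which $C_m\|u\|_{Z(J)}^p\leq\frac12$. By \eqref{Strich} and \eqref{forced}, $\|u\|_{\dot S^s(J)}\leq CA$ on each of them. Under the additional assumptions, also $\|u\|_{S^0(J)}\leq CA$. Summing over $J$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rate}]
We may assume $\kappa=s'-s\leq1$. We denote by $C_*$ constants that may depend on $u(0)$ and $\kappa$. Let $0<t<T_+$, $I=[0,t]$, $h=0$ and $A=\max(2,\sup_I\|u\|_{\dot H^s})$. By \eqref{Lambdabound}, $\Lambda(t',N)\leq C_*\min(1,N^{-\kappa})$ for all $t'$.

Fix $k$ so that $m>\max(2,p)$ and $2/m<\gamma\kappa$. For times $t'\geq t$, the estimate \eqref{Lk} concerns the free continuation $U(t')=e^{i(t'-t)\Delta}u(t)$. It gives $\|U(t')\|_k\leq C_*\exp(A^C)$, whence
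\begin{equation}\label{U}
\|U\|_{Z([t,T_+))}\leq C_*\exp(A^C)(T_+-t)^{1/m}.
\end{equation}
On the other hand, by \eqref{Strich}, the nonlinear solution satisfies on each $[t,t']\subset[t,T_+)$
\[
\|u\|_{\dot S^s}\leq CA+C_*\|u\|_Z^p\|u\|_{\dot S^s},\qquad\|u\|_Z\leq\|U\|_Z+C_*\|u\|_Z^p\|u\|_{\dot S^s}.
\]
If the left-hand side of \eqref{U} were smaller than $c_*A^{-1/(p-1)}$, with $c_*>0$ small and independent of $t$, a continuity argument would give $u\in\dot S^s([t,T_+))$. This is impossible since $T_+<\infty$. Hence
\[
(T_+-t)^{-1/m}\leq C_*\exp(A^C),
\]
with $C=C(d,p)$. For $t$ close to $T_+$, this implies $A\geq|\log(T_+-t)|^{1/(2C)}>2$.
\end{proof}

\section{Scattering for general nonlinearities}\label{S:scatt}

In this section Assumption \ref{B} holds. Theorem \ref{T:general} is a consequence of the following lemma.

\begin{lemma}\label{L:small}
For every $A$ there exist $\beta>0$ and $C(A)$ with the following property. If $u$ is an $H^s$ solution of \eqref{NLS} on a compact interval $J$, with $\sup_J\|u\|_{H^s}\leq A$ and $\int_J\BB(u)\leq\beta$, then $\|u\|_{S^s(J)}\leq C(A)$.
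\end{lemma}

\begin{proof}
For small $\vartheta>0$, write
\[
\Big(\frac1{2p_j},\frac1{dp_j}\Big)=\vartheta\Big(\frac14,\frac14\Big)+(1-\vartheta)\Big(\frac1m,\frac1k\Big).
\]
Then $m>2$ and $k<\infty$. Moreover, $\alpha=\frac d2-\frac2m-\frac dk$ tends to $\frac d2-\frac2{p_j}\in(0,s)$ as $\vartheta\to0$. By H\"older's inequality and \eqref{embed}, on any subinterval of $J$,
\[
\|P_Nu\|_{L^{2p_j}_tL^{dp_j}_x}\leq C\big(N^{d-3}\beta\big)^{\vartheta/4}\big(N^\alpha\min(1,N^{-s})\|u\|_{S^s}\big)^{1-\vartheta}.
\]
This is summable in $N$ if $\vartheta$ is small enough. By \eqref{lower}, $h=\sum_jg_j(u)$ satisfies
\begin{equation}\label{hsmall}
\|h\|_{L^1_tH^s_x}\leq C\sum_j\beta^{\vartheta p_j/4}\|u\|_{S^s}^{1+(1-\vartheta)p_j}.
\end{equation}
On a subinterval where $\|h\|_{L^1_tH^s_x}\leq1$, Proposition \ref{P:bound} gives $\|u\|_{S^s}\leq C(A)$. If $\beta$ is small in terms of $A$, \eqref{hsmall} then improves the bound on $h$ to $\frac12$. By continuity, both bounds hold on all of $J$.
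\end{proof}

\begin{proof}[Proof of Theorem \ref{T:general}]
By conservation of the mass, $u$ is bounded in $H^s$ on $[0,T_+)$. Suppose that
\begin{equation}\label{finiteB}
\int_0^{T_+}\BB(u(t))\,dt<\infty .
\end{equation}
Dividing $[0,T_+)$ into finitely many intervals and applying Lemma \ref{L:small}, we get $u\in S^s([0,T_+))$. Hence $T_+=\infty$ and $u$ scatters.

Since $\BB(u)\leq C\|u\|_{H^1}^4$, \eqref{finiteB} would hold if $T_+$ were finite. This proves that $T_+=\infty$.

Now assume $\rho\,G'(\rho)\geq G(\rho)$, and apply Lemma \ref{L:Mor} to $w=u$ and $\NN=g(u)$. We have $\Im(g(u)\bar u)=0$ and $2\Re(g(u)\nabla\bar u)=\nabla G(|u|^2)$, so that
\[
\int\Re\big(2g(u)\,Y\cdot\nabla\bar u+g(u)\bar u\Div Y\big)=\int\big(|u|^2G'(|u|^2)-G(|u|^2)\big)\Div Y\geq0 .
\]
Thus $\int_0^\infty\BB(u)\leq C\sup_{t\geq0}\|u(t)\|_{H^1}^4$. This is \eqref{finiteB}, and the proof is complete.
\end{proof}

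\end{document}
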